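# A central limit theorem for the chromatic number of $G(n,1/2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heckel and Riordan conjectured that the chromatic number of $G(n,1/2)$ is asymptotically normal, with fluctuations determined by the number of independent sets of one particular size. We prove both statements along a set of integers $n$ of density one, and we find the scale of the fluctuations up to a factor $1+o(1)$. We first describe near-optimal colorings by planting their classes and estimating a lower-tail probability for the additional independent sets. We then show that the entropy of these colorings is linear in the number of colors, with an explicit slope.

## 1 Introduction

What is the limiting distribution of the chromatic number $\chi$ of $G(n,1/2)$? One can ask about its location, its width and its shape. We are concerned with the shape, and begin with what is known about the other two.

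Bollobás [4] proved that $\chi\sim n/(2\log_2n)$ with high probability. Heckel [9] reduced the error to $o(n/\log^2n)$. Heckel and Panagiotou [11] obtained an error of $O(n^{0.99})$ when the class sizes are suitably bounded. Petkov [18] recently used a second moment calculation of this kind, for all large $n$, to separate $\chi$ from the cochromatic number.

Shamir and Spencer [20] showed that the width is $O(\sqrt n)$, and Alon improved this to $O(\sqrt n/\log n)$ (see [19]). Answering a question of Bollobás and Erdős (see [5]), Heckel [10] proved a polynomial lower bound for infinitely many $n$. Heckel and Riordan [12] raised it to $n^{1/2-o(1)}$, again for infinitely many unspecified $n$.

For the shape, Heckel and Riordan [12, Conjectures 13 and 14] predicted a Gaussian limit, perfectly correlated with a count of independent sets. As far as we know, no limit law for $\chi$ has been proved along any sequence of $n$.

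Our starting point is the work of Lintott, Perkins and Yap [16] on a different problem, the probability that a sparse random graph has exactly $k$ triangles. They fix the configuration of triangles, estimate the probability that no further triangle appears, and discard atypical configurations by a correlation inequality. We apply this scheme with large independent sets in place of triangles.

### 1.1 Main results

Let $\mu_j=\binom nj2^{-\binom j2}$, and let $a$ be the largest $j$ with $\mu_j\ge\sqrt n$. Write
$$\mu=\mu_a=n^{1+\gamma},$$
so that $-1/2\le\gamma\le1/2+o(1)$. Let $X$ be the number of independent sets of size $a$ in $G(n,1/2)$.

**Assumption 1.** For a fixed $\epsilon\in(0,0.01]$ we have $\epsilon\le|\gamma|\le1/2-\epsilon$.

Up to $o(1)$, the number $\gamma$ is congruent modulo $1$ to $2\log_2n-2\log_2\log_2n+2\log_2e$. So Assumption 1 fails only on a set of upper density $O(\epsilon)$.

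Put $c=2/\log2$ and
$$\psi(y)=y+(1-y)\log(1-y),\qquad\Theta(q)=\sum_{i\ge0}q^i2^{-\binom i2},\qquad m(q)=\frac{q\Theta'(q)}{\Theta(q)}.$$
For $\gamma>0$, let $x^*\in(0,1)$ solve $c\psi(x^*)=\gamma x^*$, let $q_\gamma$ solve $m(q_\gamma)=c-\gamma$, and set $x(\gamma)=\min\{x^*,1/\Theta(q_\gamma)\}$. Define
$$g(n)=\frac{\sqrt\mu\,\log(n/\mu)}{c\log^2n}\quad(\gamma<0),\qquad\qquad g(n)=\frac{x(\gamma)\,n}{c^2\sqrt\mu\,\log^3n}\quad(\gamma>0).$$

**Theorem 1.1.** *Let $f(n)$ be a median of $\chi$. Under Assumption 1,*
$$\frac{\chi-f(n)}{g(n)}+\frac{X-\mu}{\sqrt\mu}\longrightarrow0\ \text{ in probability},\qquad\frac{\chi-f(n)}{g(n)}\xrightarrow{\ d\ }N(0,1).$$

Letting $\epsilon$ tend to zero slowly gives the following.

**Corollary 1.2.** *The conclusions of Theorem 1.1 hold along a set of integers of density one.*

This proves Conjectures 13 and 14 of [12] for edge probability $1/2$ and almost all $n$. (The correlation is negative, so the normalization in Conjecture 14 is $-g(n)$.) Those conjectures also exclude $|\gamma|\to1/2$. They do include $\gamma\to0$, and we do not treat that case.

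### 1.2 Proof outline

Planting a coloring with $\ell$ classes of size $a$ raises the mean of $X$ by about $\ell$, which is many standard deviations. For the coloring to occur in a typical graph, the number of *additional* independent $a$-sets must therefore lie in its lower tail. As in [16], we multiply the weight of each configuration by this conditional probability, and remove atypical configurations with Harris's inequality.

The corrected first and second moments locate $\chi$ well enough to determine how two near-optimal colorings can overlap. The use of profiles and intersection cells comes from [9, 11], and see also [18]. Restricting to nearly maximal matchings is similar to [3]. Boosting a small probability by concentration goes back to Frieze [7].

This locates $\chi$ only up to an error much larger than $g(n)$. To go further we introduce a weighted count $Z_k$ of $k$-colorings. We show that deleting a small set of vertices has an effect on $Z_k$ that depends essentially on the size of the set alone. This adapts the comparison of maximum and median weights due to Johansson, Kahn and Vu [15]. It yields
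$$\log Z_k\sim\beta(k-\chi),\qquad\beta\sim c\log^2n .$$

Finally we bound the variance of $\log Z_k$ from above and its covariance with $X$ from below. The bounds match, so $\log Z_k$ is asymptotically an affine function of $X$. The covariance bound uses planting, as in [10, 12].

For small positive $\gamma$ there is an extra difficulty: the classes of size $a$ must form a nearly maximum matching. This is where the method of [11] stops. We handle it with a fractional-power partition function and a cavity computation, two ideas from spin glass theory [1, 17].

### 1.3 Notation

Throughout, $G\sim G(n,1/2)$ has vertex set $[n]$ and Assumption 1 holds. Logarithms are natural and constants may depend on $\epsilon$. We pass to subsequences freely, and so assume that bounded parameters such as $\gamma$ converge.

We write $A\prec B$ if $A\le n^{-\Omega(1)}B$, and $A\approx B$ if $|A-B|\prec B$. The notation $\tilde O$ hides powers of $\log n$. An event holds *with overwhelming probability* (wop) if it fails with probability $n^{-\omega(1)}$. *Increasing* always refers to adding edges. Set
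$$Q=\min\{\mu,n^2/\mu\}=n^{1-|\gamma|},\qquad w_j=2^{-\binom j2}/j!,$$
so that $\sqrt n\prec Q\prec n$. Set $\psi(y)=1$ for $y\ge1$. On $[0,1]$ we have $y^2/2\le\psi(y)\le y^2$, and falling factorials satisfy $(N)_s\ge N^se^{-N\psi(s/N)}$.

A size $j$ is *normal* if $a-\log^{2/3}n\le j\le a$. We have $a\sim c\log n$ and $2^a=\Theta(n^2/\log^2n)$. So for $0.9n\le N\le n$, the ratio $N^{j-1}w_{j-1}/(N^jw_j)$ is at most $n$ for $j\le a$, and is $n^{1-o(1)}$ for normal $j$.

A *packing* $\sigma$ is a family of disjoint vertex sets, called classes. We use the following notation.

- $V(\sigma)$ is the union of the classes, and $\Pi(\sigma)$ is the set of pairs lying inside a class.
- $\sigma_a$ is the family of classes of size $a$. A *matching* is a packing of $a$-sets.
- $R(\sigma,\tau)=|\Pi(\sigma)\cap\Pi(\tau)|$, and $R^*(\sigma,\tau)$ counts the common pairs that are not inside a class of $\sigma_a\cap\tau_a$.
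- $\mathcal I_j$ is the family of independent $j$-sets of $G$, and $\mathcal H=\mathcal I_a$.

A *coloring* is a partition into independent sets of size at most $a+3$. With probability $1-O(n^{-2})$ there is no larger independent set, so we may define $\chi$ using such colorings.

**Organization.** Section 2 contains the lower-tail estimate. Sections 3 and 4 count colorings and pairs of colorings, and Section 5 deduces the structure of near-optimal colorings. Section 6 shows that their entropy is linear. Section 7 proves Theorem 1.1.

## 2 Estimating the Probability of Few Additional Independent Sets

Harris's inequality [8] says that under a product measure an increasing function is positively correlated with an increasing function, and negatively correlated with a decreasing one. We use two further tools.

**Theorem 2.1** (Janson [13]; Janson and Warnke [14, Theorem 1]). *Let $Y=\sum I_\alpha$, where $I_\alpha$ indicates that all trials in a prescribed subset of a family of independent trials succeed. Let $\lambda=\mathbb EY$ and $\pi_0=\max\mathbb EI_\alpha$. Let $\lambda\theta$ be the sum of $\mathbb EI_\alpha I_{\alpha'}$ over ordered pairs of distinct indices sharing a trial. For $y\in[0,1]$,*
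$$\mathbb P[Y\le(1-y)\lambda]\le\exp\big(-\lambda\psi(y)/(1+\theta)\big).$$
*If $\pi_0,\theta\le2^{-14}$ and $y^2\lambda\ge1$, this probability is at least*
$$\exp\Big(-\big(1+O(\pi_0^{1/8}+\theta^{1/8}+(y^2\lambda)^{-1/4})\big)\lambda\psi(y)\Big).$$

**Theorem 2.2** (Talagrand [21]). *Let $A,B$ be subsets of a discrete cube with the uniform measure. Suppose that each $u\in A$ has a nonnegative vector $(q_e)$ with $\sum q_e^2\le r$ and $\sum_{e:u_e\ne v_e}q_e\ge d$ for all $v\in B$. Then $\mathbb P[A]\,\mathbb P[B]\le e^{-d^2/(4r)}$.*

For $j=a+O(1)$, the usual second moment calculation for cliques gives
$$b_j:=\sum_{i=2}^{j-1}\binom ji^2\frac1{\mu_i}=n^{o(1)}\big(n^{-2}+\mu_{j-1}^{-1}\big).\tag{1}$$
Indeed, the terms decrease geometrically for $i\le j/3$, increase geometrically for $i\ge2j/3$, and are $n^{-\Omega(\log n)}$ in between.

The expected number of ordered pairs of distinct members of $\mathcal I_j$ sharing a pair is at most $\mu_j^2b_j$. Since $\mu b_a\prec n^{-1/2}$, we have $\operatorname{Var}X\approx\mu$. The Stein–Chen bound for positively related indicators [2] says that the total variation distance from $X$ to $\mathrm{Pois}(\mu)$ is at most $\operatorname{Var}X/\mu-1+2^{1-\binom a2}$. Hence $(X-\mu)/\sqrt\mu$ tends to $N(0,1)$.

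Let $\xi=n^{1/4}\sqrt\mu$ and $\mathcal X=\{X\le\mu+\xi\}$. This event is increasing and has probability $1-O(n^{-1/2})$.

Fix $K_0=Qn^{-\delta_0}$ with $\delta_0>0$ a sufficiently small constant. The finitely many fixed error terms $\prec Q$ that occur below, such as $\sqrt n$ and $Q^2/n$, are then $\prec K_0$. Write $\mathbb P_\sigma$ and $\mathbb P_{\sigma,\tau}$ for the product measures obtained by conditioning the indicated classes to be independent.

**Lemma 2.3.** *Let $\sigma,\tau$ be packings with classes of size at most $a$, and let $t=|\sigma_a\cup\tau_a|$.*

*(a) Under $\mathbb P_\sigma$, the expected number of sets in $\mathcal H\setminus\sigma$ containing a pair of $\Pi(\sigma)$ is $\prec\sqrt n$.*

*(b) $\mathbb P_{\sigma,\tau}[\mathcal X]\le\exp(-\mu\psi(t/\mu)+K_0)$, and this probability is zero if $t>\mu+\xi$.*

*(c) If $\tau=\sigma$ and $t\le\mu$, then $\mathbb P_\sigma[\mathcal X]\ge\exp(-\mu\psi(t/\mu)-K_0)$.*

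*Proof.* (a) Take a uniformly random $a$-set and sum over its intersections of sizes $2,\dots,a-1$ with the classes, giving an intersection of size $i$ the weight $2^{\binom i2}$. One class contributes at most $b_a$. The events of containing given disjoint sets are negatively correlated. So the expectation is at most $\mu((1+b_a)^n-1)\prec\sqrt n$.

(b) Let $Y$ count the members of $\mathcal H$ containing no pair of $\Pi(\sigma)\cup\Pi(\tau)$. Its mean is $\mu-\tilde O(\mu/n)$, and Theorem 2.1 applies with $\pi_0,\theta\le n^{-1/2}$. Since $X\ge Y+t$, we may use the upper bound with $y=(t-2\xi)_+/\mu$. We have $\mu\psi(t/\mu)\le Q$, and changing $t$ by $O(\xi)$ changes this quantity by $\tilde O(n^{1/4}\sqrt Q)\prec Q$.

(c) The event $\mathcal X$ holds if $Y\le\mu-t$ and the count in (a) is at most $\sqrt n$. Both events are increasing, and the second has probability at least $1/2$. Apply Harris's inequality and the lower bound of Theorem 2.1 with $y=\min\{1,(t+\xi)/\mu\}$. ∎

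## 3 Coloring Profiles

A partition with $k_j$ classes of size $j$, for $1\le j\le a$, has *profile* $\mathbf k=(k_j)$. We write $|\mathbf k|=\sum k_j$ and $\ell=k_a$. There are $e^{\tilde O(1)}$ profiles, so we sum over them without comment. The expected numbers of colorings with profile $\mathbf k$, and of matchings of size $\ell$ in $\mathcal H$, are
$$E(\mathbf k)=n!\prod_j\frac{w_j^{k_j}}{k_j!},\qquad E_\ell=(n)_{a\ell}\frac{w_a^\ell}{\ell!}.$$

If $\gamma<0$, put $\ell^*=\mu$. If $\gamma>0$, let $\ell^*$ be the largest $\ell$ with $\log E_\ell\ge\mu\psi(\ell/\mu)$. With $y=a\ell/n$ we have $\log E_\ell=(\gamma y/c-\psi(y))n+o(n)$, so $a\ell^*/n=x^*+o(1)$. Comparing power series gives $-\log(1-x^*)>2\psi(x^*)/x^*=2\gamma/c$. Thus, for $\gamma>0$ and a small constant $\eta_0>0$,
$$\mu(1-x^*+2\eta_0)^a\prec K_0,\qquad E_{\ell+1}/E_\ell\le n^{-\gamma}\ \text{ when }\ell\sim\ell^*.\tag{2}$$

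We now construct the optimal profile. Given $q\in[3/2,16]$, put
$$\rho=(a-1)2^{a-2}/q,\qquad\kappa_j=z\rho^jw_j,\qquad\ell_0=\min\{\kappa_a,\ell^*\},\qquad x=a\ell_0/n.$$
Let $\bar\kappa=(\kappa_1,\dots,\kappa_{a-1},\ell_0)$, and choose $z>0$ so that $\sum j\bar\kappa_j=n$. The ratio $\kappa_{a-1-i}/\kappa_{a-1}$ is at most $q^i2^{-\binom i2}$, and is asymptotic to it for fixed $i$. Also $\kappa_{a-1}/\kappa_a\sim2q$. Using $\Theta(2q)=1+2q\Theta(q)$, we find
$$x=\min\{x^*,1/\Theta(2q)\}+o(1)\quad(\gamma>0),\qquad x\prec1\quad(\gamma<0).$$
Moreover,
$$n\log\frac ne+\sum_j\bar\kappa_j\log\frac{ew_j}{\bar\kappa_j}=\Big(\frac{\gamma+(1-x)(1+m(q))}c-1\Big)n+o(n).$$
Summing the series gives
$$m(3/2)<1.3,\quad m(2)<1.7,\quad m(16)>4,\quad\Theta(3/2)>4,\quad\Theta(2)>6,\quad\Theta(3)>13.4.$$
By continuity we may fix $q$ so that the left side of the preceding identity is zero. Then
$$x<0.075,\qquad(1-x)(1+m(q))=c-\gamma+o(1).\tag{3}$$
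The left side of this equation increases with $q$, and $m(2q)=(1-1/\Theta(2q))(1+m(q))$. It follows that $x=x(\gamma)+o(1)$ when $\gamma>0$.

Define
$$\beta=-\log z\sim c\log^2n,\qquad\phi=\ell_0/\mu,\qquad J=\mu\psi(\phi),\qquad k_0=|\bar\kappa|+J/\beta,$$
and let $I(k,\kappa)=k\log(k/\kappa)-k+\kappa$. Stirling's formula gives, for every profile,
$$\log E(\mathbf k)-J=\beta(|\mathbf k|-k_0)+(\ell-\ell_0)\log\frac{\kappa_a}{\ell_0}-\sum_jI(k_j,\bar\kappa_j)+\tilde O(1).\tag{4}$$

For $K_0\le K\prec Q$, call $\mathbf k$ *$K$-regular* if
$$\sum_{j<a}I(k_j,\kappa_j)\le K,\qquad\phi|\ell-\ell_0|\le K,\qquad\ell\le\ell^*+K_0.$$
In that case $k_j\approx\bar\kappa_j$ for $j=a-O(1)$, and $\mu\psi(\ell/\mu)=J+\tilde O(K)$. After $\tilde O(K)$ classes are discarded, all remaining classes are normal and $k_j\le(1+1/\log n)\bar\kappa_j$ for every $j$.

For the profile $\mathbf k$ of a partition of an $N$-set, and $\mathbf h\le\mathbf k$ supported on normal sizes, put
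$$s=\sum_jjh_j,\qquad D_{\mathbf k}(\mathbf h)=\frac1{(N)_s}\prod_j\binom{k_j}{h_j}^2\frac{h_j!}{w_j^{h_j}}.$$

**Lemma 3.1.** *Let $\mathbf k$ be $K$-regular.*

*(a) Let $\mathbf k^-=(k_1,\dots,k_{a-1})$ and $N=n-a\ell$. If $s\le0.63N$, then $D_{\mathbf k^-}(\mathbf h)\le\exp(\sqrt n-|\mathbf h|)$.*

*(b) If $y=n-s\le0.42n$, then $D_{\mathbf k}(\mathbf h)E(\mathbf k)\le\exp(\tilde O(K)-\Omega(y))$.*

*Proof.* (a) Let $d=1+\gamma+c\log(1-x)$ and $u=1/\Theta(q)$. Then $N^{a-1}w_{a-1}=n^{1+d+o(1)}$ and $ak_{a-1}\sim uN$. If $\gamma>0$, then $d>3/4$ and $u<1/4$. If $\gamma<0$, then $d\ge1/2+\epsilon-o(1)$, and (3) gives $q>2$ and $u<1/6$. In both cases $d\ge3u$.

We have
$$D_{\mathbf k^-}(\mathbf h)\le e^{N\psi(s/N)}\prod_j\frac{\big(n^2/(N^jw_j)\big)^{h_j}}{h_j!}.$$
If $s=o(N)$, this is at most $(n^{1-d+o(1)})^{|\mathbf h|}/|\mathbf h|!$, which suffices. If $s/N\to t>0$, its logarithm is at most
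$$\big(c\psi(t)-dt-(t-u)_+\big)N/c+o(n).$$
The bracket is negative for $t\le u$, since $c\psi(t)<3t^2$. At $t=0.63$ we have $c\psi(t)<0.76$ and $dt+t-u>0.77$. By convexity the bracket is negative on $[u,0.63]$ too.

(b) With $r_j=k_j-h_j$,
$$D_{\mathbf k}(\mathbf h)E(\mathbf k)=y!\prod_j\binom{k_j}{r_j}\frac{w_j^{r_j}}{r_j!}.$$
At the cost of a factor $e^{\tilde O(K)}$, we may assume that $(r_j)$ is supported on normal sizes and that $r_j\le(1+1/\log n)\bar\kappa_j$. Then $\sum r_j\sim y/a$. If $\bar\imath$ is the mean of $a-j$ with weights $r_j$, the logarithm of the display is at most
$$y\log\frac y{en}+\frac{(\gamma+\bar\imath)y}c+o\Big(y\log\frac ny\Big)+O(\log n).\tag{5}$$

Under the law proportional to $q^i2^{-\binom i2}$, the means of $2^i$ and $2^{-i}$ are $2q+u$ and $(1-u)/q$. Their product is at most $2$, so Jensen's inequality gives $2q+u\le2^{1+m(q)}$. By (3), the mean of $2^{a-j}$ with weights $\bar\kappa_j$ is therefore at most
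$$2\cdot2^{(c-\gamma)/(1-x)}+o(1)\le2.36\cdot2^{c-\gamma}.$$
Jensen's inequality now gives $\gamma+\bar\imath\le c+\log_2(2.37n/y)$. So the main terms of (5) total at most $\frac y2\log(2.37y/n)$, and $2.37\cdot0.42<1$. ∎

## 4 Counting Pairs of Colorings

A *cell* of two partitions $\sigma,\tau$ is an intersection $S\cap T$ of normal classes $S\in\sigma$ and $T\in\tau$. It is *large* if its size is at least $t_0=\lceil\log_2n+\log^{2/3}n\rceil$, and then $S$ and $T$ are *matched*. Since $t_0>a/2$, each class is matched at most once.

**Lemma 4.1.** *Let $\sigma,\tau$ be independent uniformly random partitions of two subsets of $[n]$, with profiles $\mathbf k,\mathbf k'$. Suppose each has $\tilde O(K)$ classes that are not normal, where $K\ge K_0$. Let $R_0$ count the common pairs outside large cells, and let $b$ count the matched pairs with $S\ne T$. Then*
$$\mathbb E\big[2^Re^{R_0/a^2+2b};\ \text{the matched classes have profiles }\mathbf h,\mathbf h'\big]\le e^{\tilde O(K)}\sqrt{D_{\mathbf k}(\mathbf h)D_{\mathbf k'}(\mathbf h')}.$$

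*Proof.* Let the subsets have sizes $N,N'$, and label the classes at random. Classes that are not normal contain $\tilde O(K)$ pairs. We sum over the labels of the matched pairs and over the vertex sets of their cells, of total size $s$.

**Small cells.** Condition on each chosen vertex set lying in its two classes, and fix $\sigma$. The other $y=N'-s$ vertices of $\tau$ fill its free places uniformly at random. If $y\le\sqrt n\,2^{\log^{2/3}n}$, the small cells contain at most $ay\le K$ pairs.

Otherwise, note that $v$ specified vertices go to specified classes with probability at most $(ea/y)^v$. There are at most $y^2a^t$ choices of a cell of size $t$ together with its class in $\tau$. So the small cells contribute a factor of at most
$$\exp\Big(\sum_{t=2}^{t_0}y^2\big(6a^22^{t/2}/y\big)^t\Big)=e^{\tilde O(1)}.$$
Here the terms with $t\le9$ are $\tilde O(1)$. The remaining terms are at most $1$, because the base is at most $y^{-1/2+o(1)}$ for $t\le\frac12\log_2n$ and is $o(1)$ throughout.

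**Large cells.** Fix the matched labels and the cell sizes. Write $j,j',t$ for the sizes of two matched classes and their cell. Summing probability times $\prod2^{\binom t2}$ over the vertex sets gives at most
$$\big((N)_s(N')_s\big)^{-1/2}\prod\binom jt\binom{j'}t\frac1{w_t}.$$
Let $s_1=\sum jh_j$ and $s_2=\sum jh'_j$. Since $(N)_{s_1}\le(N)_sn^{s_1-s}$, this is at most
$$\bigg(\frac{\prod w_j^{-h_j}}{(N)_{s_1}}\cdot\frac{\prod w_j^{-h'_j}}{(N')_{s_2}}\bigg)^{1/2}\prod\varepsilon(j,t)\varepsilon(j',t),\qquad\varepsilon(j,t)=\binom jt\Big(\frac{n^{j-t}w_j}{w_t}\Big)^{1/2}.$$
We have $\varepsilon(j,j)=1$ and $\varepsilon(j,j-1)=n^{-1/2+o(1)}$. Also $\varepsilon(j,t-1)\le\varepsilon(j,t)/2$ for $t\ge t_0$. So each matched pair with $S\ne T$ contributes at most $n^{-1/2+o(1)}$ after summing over $t$.

**Labels.** The matched classes can be chosen in $\prod\binom{k_j}{h_j}\binom{k'_j}{h'_j}$ ways. Suppose the $b$ unequal pairs use $v_j$ and $v'_j$ classes of size $j$, so that $h_j-v_j=h'_j-v'_j$. The number of pairings is at most
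$$b!\prod_j\binom{h_j}{v_j}\binom{h'_j}{v'_j}(h_j-v_j)!\le b!\,n^b\prod_j\frac{\sqrt{h_j!\,h'_j!}}{v_j!\,v'_j!}.$$
The sum over $(v_j)$ and $(v'_j)$ is at most $\prod_j\sqrt{h_j!h'_j!}\cdot(na^2)^b/b!$. Summing over $b$, with the factor $n^{-b/2+o(b)}$, costs $\exp(n^{1/2+o(1)})\le e^K$. ∎

Call the situation *critical* if $\gamma>0$ and $x=x^*+o(1)$. A coloring $\sigma$ with a $K$-regular profile is *$K$-typical* if the following hold.

1. There are no $K$ disjoint sets in $\mathcal H\setminus\sigma$ that each contain a pair of $\Pi(\sigma)$.
2. In the critical case, there are no $K$ disjoint sets in $\mathcal H$ avoiding $V(\sigma_a)$.

Disjoint sets have independent indicators. So Lemma 2.3(a) and (2) give
$$\mathbb P_\sigma[\sigma\text{ is not }K\text{-typical}]\le e^{-K}.\tag{6}$$
Being typical is an increasing property.

A pair $(\sigma,\tau)$ is *near* if more than $0.581n/a$ matched pairs have both classes smaller than $a$. Any other pair is *locked* if $\gamma<0$, or if the situation is critical and $|\sigma_a\triangle\tau_a|\le\eta_0n/a$. The remaining pairs are *free*. Put $\tilde E(\mathbf k)=e^{-J}E(\mathbf k)$ and $h_0=\ell_0^2/\mu$.

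**Lemma 4.2.** *Let $\mathbf k,\mathbf k'$ be $K$-regular with $\ell\le\ell'$, and let $P=\tilde E(\mathbf k)\tilde E(\mathbf k')$. Let the sums below run over pairs of $K$-typical colorings with these profiles. Then, for $0\le t\le h_0$,*
$$\mathbb E\,\mathbf 1_{\mathcal X}\sum_{\rm near}e^{|\sigma\triangle\tau|}\le e^{\tilde O(K)}\sqrt P,\tag{7}$$
$$\mathbb E\,\mathbf 1_{\mathcal X}\sum_{\rm free}e^{R^*/a^2}\Big(1+e^{t^2/(4h_0)}\mathbf 1_{|\sigma_a\cap\tau_a|>h_0+t}\Big)\le e^{\tilde O(K)}P,\tag{8}$$
$$\mathbb E\,\mathbf 1_{\mathcal X}\sum_{\rm locked}e^{R^*/a^2+|\sigma_a\triangle\tau_a|}\le e^{\tilde O(K)}P\,e^J/E_{\ell'}.\tag{9}$$
*Whenever locked pairs can occur, $e^J/E_{\ell'}\le e^{\tilde O(K)}$.*

*Proof.* Two partitions are both colorings with probability $2^{R-|\Pi(\sigma)|-|\Pi(\tau)|}$. Given this, Lemma 2.3(b) bounds the probability of $\mathcal X$ by $e^{-J+\tilde O(K)}$.

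**Near pairs.** The matched classes cover at least $0.58n$ vertices on each side. If they leave $y$ and $y'$ vertices uncovered, then $|\sigma\triangle\tau|\le2b+2(y+y')/a+\tilde O(K)$. Lemmas 4.1 and 3.1(b) give (7).

For the other pairs, write $M=\sigma_a$, $M'=\tau_a$ and $h=|M\cap M'|$. Let $R^-$ count the pairs common to $\sigma\setminus M$ and $\tau\setminus M'$. Typicality gives $R^*\le R^-+Ka^2$. Condition on $M,M'$ and apply Lemmas 4.1 and 3.1(a) to the smaller classes, noting that $0.581n\le0.63N$. This gives
$$\mathbb E\big[2^{R^-}e^{R^-/a^2};\ \text{not near}\big]\le e^{\tilde O(K)}.$$
It remains to average $2^{h\binom a2}\mathbb P_{\sigma,\tau}[\mathcal X]$ over uniformly random matchings $M,M'$.

**Free pairs.** The average of $2^{h\binom a2}\mathbf 1_{|M\cap M'|=h}$ is at most
$$\binom\ell h\binom{\ell'}h\frac1{E_h}\le\frac{(\ell\ell'/\mu)^h}{h!}e^{n\psi(ah/n)}.$$
For free pairs, $ah/n$ stays below $x^*$ by a constant. Considering separately $ah=o(n)$ and $ah=\Theta(n)$ shows that the display is at most $e^{-h}$ when $h>Qn^{\epsilon/4}$. These terms are negligible.

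For smaller $h$ we have $n\psi(ah/n)\le K_0$ and $\ell\ell'/\mu=h_0+O(K)$. Lemma 2.3(b) gives
$$e^{2J}\,\mathbb P_{\sigma,\tau}[\mathcal X]\le\exp\big(h_0-2h_0+\tilde O(K)\big).$$
So the normalized term is at most $e^{\tilde O(K)}\mathbb P[\mathrm{Pois}(\ell\ell'/\mu)=h]$. The Poisson tail bound gives (8).

**Locked pairs.** Fix $M$ and put $v=|M'\setminus M|\ge|M\setminus M'|$. It suffices to show that the sum of $e^{2v}2^{-v\binom a2}$ over the possible $M'$ is at most $e^{\tilde O(K)}$. If $\gamma<0$, then $\mathcal X$ forces $v=O(K)$, and this is immediate.

In the critical case there are at most $n^v/v!$ choices of $M\setminus M'$. The new sets avoid $V(M\cap M')$. By typicality, all but $K$ of them meet $V(M\setminus M')$. By (2), the number of such $a$-sets times $2^{-\binom a2}$ is at most $vK_0/n$. So the sum is at most
$$e^{\tilde O(K)}\sum_ve^{2v}\frac{n^v}{v!}\frac{(vK_0/n)^v}{v!}\le e^{\tilde O(K)}.$$

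The last assertion follows from (2) and $\ell'\le\ell^*+K_0$ if $\gamma>0$, and from Stirling's formula if $\gamma<0$. ∎

## 5 Excluding Atypical Colorings

**Lemma 5.1.** *There is $K_2$ with $K_0\prec K_2\prec Q$ such that wop $\chi\le k_0+K_2/2$.*

*Proof.* Let $K_1=\sqrt{K_0Q}$. Take a profile with $\lceil k_0+K_1\rceil$ classes and with $k_j=\lfloor\kappa_j\rfloor$ for $j\le a-3$. Let $\ell=\lfloor\ell_0\rfloor$ if $\gamma<0$, and $\ell=\lfloor\ell_0-K_1\rfloor$ if $\gamma>0$. This determines $k_{a-1}$ and $k_{a-2}$, which are within $\tilde O(Q)$ of $\kappa_{a-1}$ and $\kappa_{a-2}$.

The profile is $K_0$-regular. By (4), $\tilde E(\mathbf k)\ge n^{K_1}$. In the critical case, (2) gives $E_\ell\ge e^Jn^{\gamma K_1}$.

Let $Y$ be $\mathbf 1_{\mathcal X}$ times the number of $K_0$-typical colorings with this profile. Lemma 2.3(c), (6) and Harris's inequality give $\mathbb EY\ge e^{-\tilde O(K_0)}\tilde E(\mathbf k)$. By Lemma 4.2, $\mathbb EY^2\le e^{K_1}(\mathbb EY)^2$, and the pairs with $R>3a^2Q$ contribute at most $e^{-2K_1}(\mathbb EY)^2$.

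Let $A$ be the event that $Y>0$ and such pairs form at most a fraction $n^{-2}$ of all pairs. The Paley–Zygmund and Markov inequalities give $\mathbb P[A]\ge e^{-K_1}/5$. For a graph in $A$, let $q_e$ be the fraction of the counted colorings with $e\in\Pi(\sigma)$. Then $\sum q_e^2\le4a^2Q$.

In a graph with $\chi\ge|\mathbf k|+d$, each of these partitions contains at least $d$ edges. Theorem 2.2 therefore gives
$$\mathbb P[\chi\ge|\mathbf k|+d]\le5\exp\big(K_1-d^2/(16a^2Q)\big).$$
Take $d=6a\sqrt{K_1Q}$ and $K_2=4d$. ∎

Call a coloring *near-optimal* if it has at most $k_0+2K_2$ classes.

**Lemma 5.2.** *There is a constant $\delta\in(0,0.01]$ such that, with $\Delta=Qn^{-\delta}$, the following increasing event $\mathcal G$ has probability $1-O(n^{-1/2})$. Here $\sigma,\tau$ range over all near-optimal colorings.*

*(G1) $|k_j-\bar\kappa_j|\le n^{-\delta}\bar\kappa_j$ for $a-4\le j\le a$, and at most $\Delta$ classes of $\sigma$ are not normal.*

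*(G2) Either $|\sigma\triangle\tau|\le\Delta$ or $R^*(\sigma,\tau)\le\Delta$.*

*(G3) Either $|\sigma_a\triangle\tau_a|\le\Delta$, or $\gamma>0$ and*
$$|\sigma_a\cap\tau_a|\le h_0+\Delta,\qquad|V(\sigma_a)\cap V(\tau_a)|\le(x^2+1/\log n)n.$$

*(G4) For $t\ge K_2$, at most $\exp(t\log^3n)$ colorings have at most $k_0+t$ classes.*

*(G5) $\mathcal X$ holds, and $|\mathcal I_j|\le(1+n^{-0.495})\mu_j$ for $a-4\le j\le a-2$.*

*Proof.* Adding edges destroys colorings and independent sets, so $\mathcal G$ is increasing. Property (G5) follows from (1) and Chebyshev's inequality. From now on we work on $\mathcal X$.

Since $\mu_{a+1}\prec\sqrt n$, wop there are no $\sqrt n$ disjoint independent $(a+1)$-sets. Splitting the classes larger than $a$ into singletons then affects $\tilde O(\sqrt n)$ classes and pairs. It identifies at most $e^{\tilde O(\sqrt n)}$ colorings with each other. So it suffices to treat colorings with no class larger than $a$, allowing $k_0+3K_2$ classes.

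Wop every matching in $\mathcal H$ has size at most $\ell^*+K_0$. This follows from $\mathcal X$ if $\gamma<0$, and from (2) and Lemma 2.3(b) if $\gamma>0$. For such $\ell$,
$$(\ell-\ell_0)\log\frac{\kappa_a}{\ell_0}+J-\mu\psi(\ell/\mu)\le\tfrac12I(\ell,\ell_0)+\tilde O(K_0).$$
If $\gamma>0$, the first term vanishes unless $\ell_0=\ell^*$, and convexity bounds the other two by $2\phi|\ell-\ell_0|$. If $\gamma<0$ and $t=\mu-\ell>0$, the left side equals $t\log(e\mu^2/(t\kappa_a))\le\mu^2/\kappa_a$. If $\gamma<0$ and $\ell\ge\mu$, it is $\tilde O(K_0)$.

By (4) and Lemma 2.3(b), the expected number of colorings with profile $\mathbf k$, on $\mathcal X$, is thus at most
$$\exp\Big(\beta(|\mathbf k|-k_0)-\tfrac12\sum_jI(k_j,\bar\kappa_j)+\tilde O(K_0)\Big).$$
This gives (G4). It also shows that wop every coloring under consideration has $\sum_jI(k_j,\bar\kappa_j)\le K_2\log^3n$. Such a profile is $K$-regular for $K=\sqrt{K_2Q}\log^3n$, which gives (G1).

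By Harris's inequality and (6),
$$\mathbb P_\sigma[\mathcal X\text{ holds and }\sigma\text{ is not }K\text{-typical}]\le e^{-K}\mathbb P_\sigma[\mathcal X].$$
So wop all these colorings are $K$-typical.

Now apply Markov's inequality to (7)–(9), where $P\le e^{\tilde O(K)}$, taking $t=K^{1/4}Q^{3/4}$. For small $\delta$ this gives (G2) and (G3), except for the last inequality. The expected number of pairs that violate it and have $R=\tilde O(Q)$ is at most $\exp(\tilde O(Q)-\Omega(n/\log^2n))$, by the hypergeometric tail bound. ∎

On $\mathcal G$, the relation $|\sigma_a\triangle\tau_a|\le\Delta$ is an equivalence relation on near-optimal colorings, by (G1) and (G3). We call its classes *clusters*.

## 6 Linear Growth of the Entropy

### 6.1 Counting cores

A *core* of a graph $H$ is a packing of independent sets of normal size. A *completion* of a core $\sigma$ is a coloring of $H$ whose normal classes are exactly those of $\sigma$. The *cost* of $\sigma$ is the least number of classes in a completion, and $\hat\sigma$ denotes a completion attaining it. With $\Lambda=\log^4n$, define
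$$Z_k(H)=\sum_\sigma\exp\big(-\Lambda(\operatorname{cost}(\sigma)-k)_+\big).$$
This is a decreasing function of $H$. Write $Z_k=Z_k(G)$, and let $\pi$ be the corresponding probability measure on cores.

For disjoint vertex sets $U,U'$, let $Z_k(U)=Z_k(G-U)$. Let $Z_k(U;U')$ be the part of this sum in which $V(\sigma_a)\cap U'=\emptyset$.

Suppose $H$ is changed to $H'$, and $d(\sigma)$ pairs of $\Pi(\hat\sigma)$ become edges. Split the affected classes into singletons. This raises the cost by at most $(a+2)d(\sigma)$, and at most $n^{(a+1)d}$ cores with $d(\sigma)=d$ have the same image. So with $\Gamma=\log^6n$, the average of $e^{-\Gamma d(\sigma)}$ is at most $(1+2/n)Z_k(H')/Z_k(H)$. Let $q_e$ be the probability that $e\in\Pi(\hat\sigma)$. Jensen's inequality gives
$$\log Z_k(H')\ge\log Z_k(H)-\Gamma\sum_{e\in H\triangle H'}q_e-2/n.\tag{10}$$
The same holds for the restricted sums.

Splitting the classes that meet $U\cup U'$ shows similarly that
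$$Z_{k'}(U;U')=e^{\pm\tilde O(1)}Z_k\quad\text{when }|U|,|U'|,|k-k'|=\tilde O(1).$$
The weight of an individual core changes by a factor of the same order. So the measure corresponding to $Z_{k'}(U;U')$ is at most $e^{\tilde O(1)}\pi$.

Set $L=n^{0.23}$ and $k_1=\lfloor k_0+K_2\rfloor$.

**Lemma 6.1.** *Wop the following holds whenever $G\in\mathcal G$, $k\le k_1+1$ and $Z_k\ge e^{L/2}$. Let $\sigma,\tau$ be independent samples from a probability measure bounded by $e^{\tilde O(1)}\pi$. With probability at least $1-\exp(-n^{0.1})$, both have cost at most $k_0+\frac32K_2$, and $|\sigma\triangle\tau|>\Delta$.*

*Proof.* The statement about costs follows from (G4).

Consider a coloring with at most $\Delta$ classes that are not normal. A pair $(v,S)$, with $S$ a class and $v\notin S$, is *light* if $v$ has at least $0.99a$ non-neighbors in $S$. Call the coloring *loose* if one of the following holds.

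1. There are more than $n^{0.2}$ light pairs.
2. For some $t\in[n^{0.2},\Delta]$ there is a set $W$, made of all the non-normal classes and at most $2t$ others, that contains $t$ disjoint independent sets of normal size, each meeting every class in fewer than $0.99a$ vertices.

Condition on a given partition being a coloring. The expected number of light pairs is at most
$$n^2\binom{a+3}{\lceil0.99a\rceil}2^{-0.99a}\le n^{0.183}.$$
Each of these events shares vertex pairs with at most $a+3$ others. So the first alternative has probability at most $\exp(-n^{0.19})$.

For the second, fix $W$, so that $|W|\le n^{1-\epsilon}$. An intersection of size $i<0.99a$ with a class has at most $|W|(2a)^i$ choices. It gains a factor $2^{\binom i2}\le n^{0.99(i-1)}$ from the conditioning. Since $2^{-\binom j2}=n^{-(1-o(1))j}$ for normal $j$, the expected number of the relevant independent sets is at most $n^{-\epsilon a/2}$. So this alternative has probability at most $\sum_{t\ge n^{0.2}}n^{2t-\epsilon at/2}$.

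We transfer these bounds to $\pi$ by Harris's inequality. Give a coloring with $i$ classes the weight $e^{-\Lambda(i-k)_+}/(Z_kN)$, where $N$ counts the colorings with the same core and $i$ classes. These weights sum to at most $n$. Given that the partition is a coloring, its weight is increasing, while looseness is decreasing. So the loose colorings have expected weight at most $2n\exp(-n^{0.19})$. Hence wop, for all $|k|\le2n$, the cores of cost at most $k_0+2K_2$ whose optimal completions are all loose have $\pi$-measure at most $\exp(-n^{0.18})$.

Now let $\sigma,\tau$ be cores with near-optimal completions $\hat\sigma,\hat\tau$ that are not loose. Suppose $|\sigma\triangle\tau|\le\Delta$ and $|\sigma\setminus\tau|\le|\tau\setminus\sigma|$. If $T\in\tau\setminus\sigma$ meets some $S\in\hat\sigma$ in at least $0.99a$ vertices, then a vertex of $S\triangle T$ gives a light pair for one of the two colorings. So at most $2n^{0.2}$ classes $T$ do this. All classes of $\tau\setminus\sigma$ lie in $V(\hat\sigma\setminus\hat\tau)$. Since the second alternative fails, $|\tau\setminus\sigma|\le4n^{0.2}$.

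Thus each $\sigma$ has at most $\exp(n^{0.21})$ such cores $\tau$, and each has measure at most $1/Z_k\le e^{-L/2}$. ∎

We ignore the exceptional samples of Lemma 6.1 from now on, as they do not affect any estimate. Completions in $G-U$ become near-optimal colorings of $G$ when $U$ is added as singletons, so (G1)–(G3) apply to them.

### 6.2 Exchanging vertices

**Lemma 6.2.** *Wop the following holds for all $|k|\le2n$ and all disjoint $B,U,U'$ of size at most $\log^3n$ with $|U|=|U'|$. Let $r$ be the sum of $q_e^2$ over pairs meeting $U'$, for the measure corresponding to $Z_k(B\cup U;U')$. Then*
$$\log Z_k(B\cup U';U)\ge\log Z_k(B\cup U;U')-\tilde O\big(\sqrt r+n^{-1/2}\big).$$

*Proof.* Condition on $G-B-U-U'$, and identify $U$ with $U'$. The two logarithms are then $\Phi(v)$ and $\Phi(u)$ for a single function $\Phi$. Here $u$ records the pairs of $G-B-U$ meeting $U'$, and $v$ records the pairs of $G-B-U'$ meeting $U$. These vectors are independent and uniform.

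Fix $t$ and $r_0\ge1/n$. By (10), Theorem 2.2 applies to the sets
$$\{\Phi\ge t,\ r\le r_0\}\quad\text{and}\quad\{\Phi\le t-2/n-\Gamma\sqrt{r_0}\log^3n\}.$$
So $u$ lies in the first and $v$ in the second with probability at most $\exp(-\frac14\log^6n)$. Take a union bound over $B,U,U',k$ and the polynomially many relevant $t,r_0\in n^{-1}\mathbb Z$. ∎

For $a-4\le j\le a-2$ and $W\subseteq[n]$, apply Theorem 2.1 to the independent $j$-sets contained in $W$, and to those not contained in $W$. By (1), each count falls more than $n^{-0.495}\mu_j$ below its mean with probability at most $\exp(-n^{1.005})$. Wop this happens for no $W$. Together with (G5), this gives
$$\mathbb P_{T\in\mathcal I_j}[T\subseteq W]=(|W|/n)^j\pm n^{-0.49}\quad\text{for all }W.\tag{11}$$

Let $\mathcal W$ be the intersection of these lower bounds with the events of Lemmas 6.1 and 6.2. It holds wop. Call $(G,k)$ *admissible* if $G\in\mathcal G\cap\mathcal W$, $k\le k_1+1$ and $Z_k\ge e^{L/2}$. Put $\zeta=\kappa_a/\mu$.

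**Lemma 6.3.** *Let $(G,k)$ be admissible, and let $S$ be a uniformly random $a$-subset of $[n]$.*

*(a) $Z_k\approx e^\beta Z_{k-1}$.*

*(b) If $|B|,|k-k'|\le\log^2n$, then $\mathbb E_S[\mathbf 1_{S\cap B=\emptyset}Z_{k'-1}(B\cup S)]\approx\zeta Z_{k'}(B)$.*

*(c) If $\gamma<0$, then $\max_SZ_{k-1}(S)\le(1+o(1))\zeta Z_k$.*

*Proof.* We suppress $B$ and the subscript of $Z$, which stays within $\tilde O(1)$ of $k$.

A *test* is a list of at most $a$ families, each equal to $\mathcal I_{a-4}$, $\mathcal I_{a-3}$, $\mathcal I_{a-2}$ or $\binom{[n]}a$. Choose independent uniform members $T_1,T_2,\dots$ of these families. Let $U'$ be their union and $u$ their total size. A term is read as zero if the sets involved are not disjoint. By (G1) and (11), for every $U$ with $|U|=u$,
$$\mathbb E_{U'}Z(U;U')\approx(1-x)^uZ(U).\tag{12}$$
We claim also that
$$\mathbb E_{U'}Z(U';U)\ge(1-n^{-\Omega(1)})(1-x)^uZ(U).\tag{13}$$

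Sample the $T_i$ with probability proportional to $Z(U;U')$. Then take independent $\sigma,\tau$ from the measure corresponding to $Z(U;U')$. By Lemma 6.2, (12) and Markov's inequality, it suffices to show that a common pair of $\hat\sigma,\hat\tau$ meets $U'$ with probability $\prec1$.

Let $W=W(\sigma,\tau)$ be the set of vertices in the pairs counted by $R^*(\hat\sigma,\hat\tau)$. Lemma 6.1 and (G2) give $|W|\le2\Delta$. We must show that each $T=T_i$ rarely meets $W$.

Condition on the other test sets. Let $\nu$ be the measure corresponding to $Z(U)$, conditioned on the $a$-classes avoiding those sets. Then $(\sigma,T)$ is a sample from $\nu$ and a uniform member of its family, conditioned on $T$ avoiding $V(\sigma_a)$ and the fixed sets. This condition has probability $\approx\theta:=(1-x)^{|T|}\ge n^{-0.225}$. Finally, $\tau$ has law $\nu$ conditioned on $T\cap V(\tau_a)=\emptyset$. Call the probability of this last event $\nu_T$.

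*Different clusters.* We have $\nu_T<n^{-\delta/2}\theta$ with probability $O(n^{-\delta/2})$. For fixed $\sigma,\tau$ in different clusters, (G3) and (11) show that a uniform $T$ avoids both matchings and meets $W$ with probability $\tilde O(\theta^2n^{-\delta})$. Dividing by $\theta\cdot n^{-\delta/2}\theta$ bounds this case by $\tilde O(n^{-\delta/2})$.

*The same cluster.* Let $\tau'$ have law $\nu$ conditioned only on lying in the cluster of $\sigma$. By (11), $T$ meets $V(\tau'_a)\setminus V(\sigma_a)$ with probability $\tilde O(n^{-\delta})$. So, except with probability $\tilde O(n^{-\delta})$, at least half of the $\nu$-mass of this cluster avoids $T$. On the cluster, the law of $\tau$ is then at most twice that of $\tau'$. By (11) again, $T$ meets any given set of size at most $2\Delta$ with probability $\tilde O(n^{-\delta})$. This proves (13).

Now average (13) over $U$ drawn from a second test with the same total size, and use (12) with the roles exchanged. By symmetry,
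$$\mathbb E_UZ(U)\approx\mathbb E_{U'}Z(U').\tag{14}$$
Summing $Z_{k'-1}(T)$ over $T\in\mathcal I_j$ counts cores with a marked class of size $j$. By (G1), averaging over a test family $\mathcal I_j$ therefore raises the subscript by one and multiplies by
$$\approx\kappa_j/\mu_j\approx z(\rho/n)^j.$$

For (a), apply (14) to $a-2$ copies of $\mathcal I_{a-3}$ and to $a-3$ copies of $\mathcal I_{a-2}$. This gives $z^{a-2}Z_k\approx z^{a-3}Z_{k-1}$.

For (b), apply (14) to the tests $\big(\binom{[n]}a,\mathcal I_{a-4}\big)$ and $(\mathcal I_{a-2},\mathcal I_{a-2})$, and use $\zeta\approx z(\rho/n)^a$.

For (c), fix $S$. Apply (13) to the second of these tests with $U=S\cup T$, and average over $T\in\mathcal I_{a-4}$. Here $Z(U';U)\le Z(U')$ and $(1-x)^u\approx1$. ∎

**Lemma 6.4.** *Suppose $G\in\mathcal G\cap\mathcal W$, $k\le k_1$ and $Z_k\ge e^L$. Then*
$$k-\chi=\big(1\pm n^{-\Omega(1)}\big)\beta^{-1}\log Z_k+\tilde O(L).$$

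*Proof.* Let $k'$ be least with $Z_{k'}\ge e^L$, so that $Z_{k'}\le e^{L+\Lambda}$. Lemma 6.3(a) gives the formula with $k'$ in place of $\chi$.

If $\chi>k'$, then $Z_{k'+1}=e^\Lambda Z_{k'}$, which contradicts Lemma 6.3(a). Conversely, splitting any $\lceil L\rceil$ normal classes of an optimal coloring into singletons produces at least $e^L$ cores. Hence $\chi\le k'\le\chi+a\lceil L\rceil$. ∎

## 7 Proof of Theorem 1.1

For $k\le k_1$ let $F=\max\{\log Z_k,L\}$. Put $A=\log\zeta$ if $\gamma<0$, and $A=\phi$ if $\gamma>0$. In both cases $A^2\mu=Qn^{o(1)}$ and $A\sqrt\mu/\beta\sim g(n)$. We show that $F-AX$ is concentrated.

### 7.1 Spreading the measure over clusters

In this subsection $\gamma>0$. The measure $\pi$ might give much of its weight to one cluster, so we modify it.

Fix a small constant $\eta\in(0,\gamma/10)$ and let $r=\lceil8/(\eta\gamma)\rceil$. For a matching $\mathcal A\subseteq\mathcal H$ with $|\mathcal A|\le2r$, let $Z[\mathcal A]=Z_{k-|\mathcal A|}(V(\mathcal A))$. This is the total weight of the cores containing $\mathcal A$. Define the decreasing function
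$$\Sigma=\sum_{\mathcal A}Z[\mathcal A]^{1-\eta}.$$
Then $\frac1{1-\eta}\log\Sigma=\log Z_k+\tilde O(1)$.

Let $\bar\pi$ choose $\mathcal A$ with probability $Z[\mathcal A]^{1-\eta}/\Sigma$, and then choose $\sigma$ from $\pi$ conditioned on $\sigma\supseteq\mathcal A$. The law of $\sigma$ is at most $e^{\tilde O(1)}\pi$.

**Lemma 7.1.** *The probability that $G\in\mathcal G\cap\mathcal W$, that $Z_k\ge e^{2L/3}$, and that two independent samples from $\bar\pi$ lie in the same cluster, is $O(1/n)$.*

*Proof.* Given $(\mathcal A,\sigma)$, choose a uniform sequence $\mathcal D$ of $r$ distinct classes of $\sigma_a\setminus\mathcal A$. Call $\mathcal D$ *essential* if the cores that contain $\mathcal A$ but no member of $\mathcal D$ have total weight at most $n^{-\gamma r/4}Z[\mathcal A]$.

**Essential sequences are rare.** The probability that $G$ is as in the lemma and $\mathcal D$ is essential is at most
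$$\Big(\frac2{\ell_0}\Big)^r\,\mathbb E\Big[\frac1\Sigma\sum_{\mathcal A}\ \sum_{\mathcal D\text{ essential}}Z[\mathcal A]^{-\eta}Z[\mathcal A\cup\mathcal D]\Big],$$
with the expectation restricted to such $G$.

For fixed $\mathcal D$, generate $G$ conditioned on $\mathcal D\subseteq\mathcal H$ by taking $G'\sim G(n,1/2)$ and deleting the edges inside the members of $\mathcal D$. Primes will refer to $G'$. Since $\mathcal G$ is increasing, $G'\in\mathcal G$. Wop $G'\in\mathcal W$ and no member of $\mathcal D$ is independent in $G'$. As $r$ is constant, the exceptions contribute $n^{-\omega(1)}$.

Outside these exceptions, $(G',k)$ is admissible by (10), and
$$\Sigma\ge\Sigma',\qquad Z[\mathcal A]\ge n^{\gamma r/4}Z'[\mathcal A],\qquad Z[\mathcal A\cup\mathcal D]=Z'_{k-|\mathcal A|-r}\big(V(\mathcal A\cup\mathcal D)\big).$$
Applying Lemma 6.3(b) $r$ times, the average of the last quantity over $r$ uniform $a$-sets is at most $(2\zeta)^rZ'[\mathcal A]$. So the probability is at most
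$$(4\mu\zeta/\ell_0)^rn^{-\eta\gamma r/4}+n^{-\omega(1)}=O(n^{-2}),$$
because $\mu\zeta=\kappa_a=O(\ell_0)$.

**Each cluster has little remaining weight.** Fix $G$ and a cluster $\mathcal C$. It remains to show that
$$\bar\pi[\sigma\in\mathcal C\text{ and }\mathcal D\text{ is not essential}]=O(1/n).$$
Let $\tau$ be a conditionally independent copy of $\sigma$ given $\mathcal A$. By the definition of essential, this probability is at most
$$n^{\gamma r/4}\,\bar\pi[\sigma\in\mathcal C\text{ and }\tau\text{ contains no member of }\mathcal D].\tag{15}$$
If $\tau\in\mathcal C$, it misses all of $\mathcal D$ with probability at most $(2\Delta/\ell_0)^r\le n^{-\gamma r/2}$.

For the other case, split $Z[\mathcal A]$ into the weight inside $\mathcal C$ and the weight outside, and let $y(\mathcal A)$ be the smaller part. Then
$$\bar\pi[\sigma\in\mathcal C,\ \tau\notin\mathcal C]\le\Sigma^{-1}\sum_{\mathcal A}y(\mathcal A)^{1-\eta}.$$
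Fix the matching $M_0$ of one member of $\mathcal C$. Bound $y(\mathcal A)$ by the outside part if at least half of $\mathcal A$ lies in $M_0$, and by the inside part otherwise. By (G3),
$$\sum_{\mathcal A}y(\mathcal A)=O(n^rQ^r)Z_k.$$
There are at most $n^{4r}$ choices of $\mathcal A$, and
$$\Sigma\ge Z_k^{-\eta}\sum_{\mathcal A}Z[\mathcal A]\ge n^{2r-o(1)}Z_k^{1-\eta}.$$
Hölder's inequality bounds this case by $n^{(4\eta-\gamma)r+o(1)}\le n^{-\gamma r/2}$. So (15) is $O(n^{-\gamma r/4})$. ∎

### 7.2 Variance and covariance

For a function $\Phi$ of $G$, write $\nabla_e\Phi=\Phi(G-e)-\Phi(G+e)$.

**Lemma 7.2.** *Let $A'\ge0$. Suppose $0\le\nabla_e\Phi\le A'\nabla_eX+r_e$ at each non-edge $e$ of each graph, where $r_e\ge0$. Then*
$$\sqrt{\operatorname{Var}\Phi}\le A'\sqrt{\operatorname{Var}X}+\Big(\mathbb E\sum_{e\notin G}r_e^2\Big)^{1/2}.$$

*Proof.* Let $G^t$ resample each pair of $G$ with probability $t$. For a vector $v$ of functions put
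$$\|v\|_*^2=\frac14\int_0^1\sum_e\mathbb E[v_e(G)v_e(G^t)]\,dt.$$
The Fourier expansion shows that this is a seminorm, that $\|v\|_*^2\le\frac14\mathbb E\sum v_e^2$, and that $\|\nabla\Phi\|_*^2=\operatorname{Var}\Phi$ (compare [6]). It is monotone on nonnegative vectors. Apply the triangle inequality, with $r_e$ evaluated at $G-e$. ∎

**Lemma 7.3.** *For $k\le k_1$ we have $\operatorname{Var}F\le(1+o(1))A^2\mu$.*

*Proof.* If $\gamma<0$, let $\Phi=F$, $\eta=0$ and $\bar\pi=\pi$. If $\gamma>0$, let $\Phi=\max\{\frac1{1-\eta}\log\Sigma,L\}=F+\tilde O(1)$. Let $q_e=\bar\pi[e\in\Pi(\hat\sigma)]$ and $q_S=\bar\pi[S\in\sigma]$.

A core with $e\notin\Pi(\hat\sigma)$ keeps its weight when $e$ is added. Using (10) and $(1-y)^{1-\eta}\ge1-y$, we get at each non-edge
$$0\le\nabla_e\Phi\le\min\Big\{\tilde O(1),\ \frac{-\log(1-q_e)}{1-\eta}\Big\}.\tag{16}$$
So $\sum_{e\notin G}(\nabla_e\Phi)^2=\tilde O(n)$ always. On an event of probability $O(n^{-1/2})$ we may therefore take $r_e=\nabla_e\Phi$, contributing $\prec Q$. The gradient vanishes at non-edges if $\Phi=L$. So we may assume that $G\in\mathcal G\cap\mathcal W$, that $G+e\in\mathcal W$ for every $e$, and that $Z_k\ge e^{2L/3}$. By Lemma 6.1 and (G2), two independent samples then have mean $R^*$ at most $\Delta+1$.

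**The case $\gamma<0$.** Let $q'_e$ be the probability that $e$ lies inside a class of $\hat\sigma\setminus\sigma_a$. Lemma 6.3(c), applied to $G+e$, gives
$$(1-q'_e)Z_k\le Z_k(G+e)+\sum_{S\in\mathcal H,\ S\supset e}Z_{k-1}(S)\le(1+2\zeta\nabla_eX)Z_k(G+e).$$
Hence $\nabla_e\Phi\le\log(1+2\zeta)\nabla_eX+\tilde O(q'_e)$. Since $\sum(q'_e)^2\le\Delta+1$ and $\zeta\to\infty$, Lemma 7.2 gives the result.

**The case $\gamma>0$.** We have
$$\sum_{S\in\mathcal H}(q_S-\phi)^2=\mathbb E_{\bar\pi\otimes\bar\pi}|\sigma_a\cap\tau_a|-2\phi\,\mathbb E_{\bar\pi}|\sigma_a|+\phi^2X.$$
Note that $h_0=\phi\ell_0=\phi^2\mu$. By (G1), (G3), (G5) and Lemma 7.1, the expectation of this sum over the graphs under consideration is $\prec Q$. Moreover,
$$\sum_e(q_e-\phi\nabla_eX)_+^2\le O\Big(a^2\sum_{S\in\mathcal H}(q_S-\phi)^2+\mathbb E_{\bar\pi\otimes\bar\pi}R^*\Big).$$
By (1), the expected number of non-edges with $\phi\nabla_eX>\eta/2$ is $\tilde O(\phi^2\mu^2b_a)\prec Q$. For the other non-edges, (16) gives
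$$\nabla_e\Phi\le(1-\eta)^{-2}\phi\nabla_eX+\tilde O\big((q_e-\phi\nabla_eX)_+\big).$$
Apply Lemma 7.2, and let $\eta$ tend to zero after $n$ tends to infinity. ∎

**Lemma 7.4.** *If $k\le k_1$ and $F\ge2L$ with high probability, then $\operatorname{Cov}(F,X)\ge(1-o(1))A\mu$.*

*Proof.* Let $G^S$ be $G$ with the edges inside a uniformly random $a$-set $S$ deleted. Then
$$\operatorname{Cov}(F,X)=\mu\,\mathbb E[F(G^S)-F(G)],$$
and the difference is nonnegative.

If $\gamma<0$, parts (b) and (c) of Lemma 6.3 show that with high probability $Z_k(G^S)\ge Z_{k-1}(S)\ge\zeta Z_k/2$. This suffices.

If $\gamma>0$, suppose that $S\notin\mathcal H$ and $F(G^S)\ge2L$. The difference is then at least $\pi[S\in\sigma]$, computed in $G^S$. The event $S\notin\mathcal H$ is independent of $(S,G^S)$. Therefore
$$\operatorname{Cov}(F,X)\ge\big(1-2^{-\binom a2}\big)\,\mathbb E\big[\mathbf 1_{F\ge2L}\,\mathbb E_\pi|\sigma_a|\big]\ge(1-o(1))\ell_0,$$
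and $\ell_0=A\mu$. ∎

*Proof of Theorem 1.1.* We have $F=L$ for $k\le-n$, and raising $k$ by one raises $F$ by at most $\Lambda$. By Lemma 5.1 and the splitting argument of Lemma 6.4, $\mathbb EF\ge\sqrt n$ at $k=k_1$. Since $L\prec A\sqrt\mu\prec\sqrt n$, we can choose $k\le k_1$ with
$$\mathbb EF\sim A\sqrt\mu\,\log n.$$
By Lemma 7.3, $F\sim\mathbb EF$ with high probability. Lemmas 7.3 and 7.4 then give
$$\operatorname{Var}(F-AX)=\operatorname{Var}F-2A\operatorname{Cov}(F,X)+A^2\operatorname{Var}X=o(A^2\mu).$$
By Lemma 6.4, with high probability
$$\chi=k-\frac F\beta+o(g(n))=\Big(k-\frac{\mathbb EF}\beta\Big)-\frac A\beta(X-\mu)+o(g(n)).$$
Since $A\sqrt\mu/\beta\sim g(n)$ and $(X-\mu)/\sqrt\mu$ tends to $N(0,1)$, both conclusions hold with the centering $k-\mathbb EF/\beta$. This centering therefore differs from $f(n)$ by $o(g(n))$. ∎
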